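\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{innerthm}{Theorem}
\newenvironment{theorem*}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\dpt}{dp}
\newcommand{\hH}{\widehat H}
\newcommand{\cA}{\mathcal A}

\title{Fixed subgroups of automorphisms of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

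\begin{abstract}
Scott's conjecture, proved by Gersten, says that an automorphism of a finitely generated free group has a finitely generated fixed subgroup. We prove the same statement for all finitely generated Coxeter groups. It was known for those with no irreducible affine parabolic subgroup of rank at least three. In fact, the subgroup fixed by any set of automorphisms is undistorted and automatic, and hence finitely presented. The main step is to show that every isomorphism of Coxeter groups preserves meets in the weak order up to a bounded error.
\end{abstract}

\section{Introduction}

A Coxeter group $W$ is generated by a finite set $S$ of involutions, subject only to relations that prescribe the orders of the products $st$ for $s,t\in S$. The \textit{fixed subgroup} of a set $\Phi\subset\Aut(W)$ is
\[\Fix(\Phi)=\{w\in W\mid \varphi(w)=w \text{ for all }\varphi\in\Phi\}.\]
Centralizers are the most familiar examples. A Coxeter group can also have infinitely many outer automorphisms, and these need not respect the reflections or the geometry of its Davis complex. This paper asks whether their fixed subgroups are nevertheless finitely generated.

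For free groups this question was Scott's conjecture. It was settled by Gersten \cite{Ger}, and other proofs were given by Cooper \cite{Coo} and by Goldstein and Turner \cite{GT}. Paulin \cite{Pau} and Neumann \cite{Neu} treated hyperbolic groups, and Minasyan and Osin \cite{MO} studied relatively hyperbolic groups. Nonpositive curvature alone is not enough. If $\chi\colon F_2\to\mathbb Z$ is onto, then the automorphism $(x,n)\mapsto(x,n+\chi(x))$ of $F_2\times\mathbb Z$ has fixed subgroup $\ker\chi\times\mathbb Z$, which is not finitely generated. Note that $F_2\times\mathbb Z$ has finite index in a Coxeter group.

In \cite{Fio}, Fioravanti proves finite generation for automorphisms of cocompactly cubulated groups that preserve the coarse median, and applies this to right-angled Coxeter groups. In \cite{FLS}, Fioravanti, Levcovitz and Sageev extend this to Coxeter groups with no irreducible affine parabolic subgroup of rank at least three. These are the groups that act cocompactly on their Niblo--Reeves cube complex \cite{CM}. The hypothesis is essential to the method, since already the $(3,3,3)$ triangle group has no proper cocompact cubulation \cite{Hag}. To our knowledge the general case has remained open. We settle it, for arbitrary sets of automorphisms.

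\begin{theorem*}{\ref{thm:main}}
Let $W$ be a finitely generated Coxeter group and let $\Phi$ be any subset of $\Aut(W)$. Then $\Fix(\Phi)$ is finitely generated, undistorted in $W$, and automatic. Moreover, $\Fix(\Phi)=\Fix(\Phi_0)$ for some finite subset $\Phi_0\subset\Phi$.
\end{theorem*}

It follows that $\Fix(\Phi)$ is finitely presented, has at most quadratic Dehn function, and has a finite index subgroup with a finite classifying space.

Our general plan is that of \cite{Pau,Fio,FLS}. One shows that automorphisms almost preserve some operation, and concludes that fixed subgroups are almost closed under it. Medians are not available here, so we use the meet $\bigwedge X$ in the weak order, which is the longest common prefix of the elements of $X$. The weak order depends on the generating set, but the next result shows that its large scale structure does not.

\begin{theorem*}{\ref{thm:iso}}
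Let $(W,S)$ and $(W',S')$ be Coxeter systems of finite rank and let $\varphi\colon W\to W'$ be an isomorphism of groups. There is a constant $K$ such that $d\big(\varphi(\bigwedge X),\bigwedge\varphi(X)\big)\le K$ for every nonempty subset $X\subset W$.
\end{theorem*}

As in \cite{FLS}, we control $\varphi$ by examining what it does to walls. No description of $\Aut(W)$ is needed. The main outside input is the existence of least elements in Shi regions (Theorem \ref{thm:shi}). Our automatic structure is modeled on the voracious language with which Osajda and Przytycki proved that Coxeter groups are biautomatic \cite{OP}.

Section \ref{sec:background} collects the facts about walls that we need. Section \ref{sec:meets} proves a stability estimate for meets, and Section \ref{sec:iso} applies it to isomorphisms. Section \ref{sec:stable} shows that a subgroup which is almost closed under meets is automatic. Section \ref{sec:fixed} deduces the results on fixed subgroups.

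\section{Background on Coxeter groups and the weak order}\label{sec:background}

Let $(W,S)$ be a Coxeter system with $S$ finite. General references are \cite{BB,Dav}. We write $\ell$ for word length and $d(x,y)=\ell(x^{-1}y)$ for the distance in the Cayley graph. A \textit{reflection} is a conjugate of an element of $S$. The \textit{wall} of a reflection $r$ is the set of edges whose endpoints are exchanged by $r$. We identify a wall with its reflection, so $W$ acts on walls by conjugation. Each wall cuts the Cayley graph into two \textit{halfspaces}, which are exchanged by the reflection. A path is a geodesic exactly when it crosses no wall twice.

Let $\Sep(x,y)$ be the set of walls separating $x$ from $y$, and put $N(x)=\Sep(1,x)$. Following a geodesic from $x$ to $y$ until it meets the wall shows that
\begin{equation}\label{eq:near}
d(x,rx)\le 2d(x,y)\qquad\text{for } r\in\Sep(x,y).
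\end{equation}

The \textit{weak order} is defined by $x\le y$ if $N(x)\subset N(y)$, or equivalently if $x$ lies on a geodesic from $1$ to $y$. Every nonempty subset $X\subset W$ has a greatest lower bound $\bigwedge X$, its \textit{meet} \cite[Theorem 3.2.1]{BB}. We measure the failure of $x\le y$ by
\[\delta(x,y)=|N(x)\smallsetminus N(y)|.\]
Thus $\delta(x,y)=0$ if and only if $x\le y$. The function $\delta$ satisfies the triangle inequality, and $d(x,y)=\delta(x,y)+\delta(y,x)$.

\begin{definition}
For $y\in W$ and a wall $r$, let $D(y,r)$ be the set of walls $q$ such that all edges of $r$ lie in the halfspace of $q$ that does not contain $y$. The \textit{depth of $r$ at $y$} is $\dpt(y,r)=|D(y,r)|$. A set $\mathcal R$ of walls is \textit{closed at $y$} if $D(y,r)\subset\mathcal R$ for all $r\in\mathcal R$.
\end{definition}

\begin{lemma}\label{lem:depth}
Let $x,y\in W$ and let $r$ be a wall.
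\begin{enumerate}[(a)]
\item The set $\Sep(y,x)$ is closed at $y$. Hence so is $N(y)\smallsetminus N(x)=\Sep(y,1)\cap\Sep(y,x)$, and $\dpt(y,r)\le d(y,ry)$.
\item If $q\in D(y,r)$, then $D(y,q)\subsetneq D(y,r)$.
\item If $y'$ lies on a geodesic from $y$ to $x$ and $r\in\Sep(y',x)$, then $D(y',r)\subset D(y,r)$.
\item Let $\mathcal R$ be closed at $y$. If $|\mathcal R|\le k$, then all its walls have depth less than $k$ at $y$. If $|\mathcal R|>k$, then more than $k$ of its walls have depth at most $k$ at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A geodesic from $y$ to $x$ that crosses $r$ has already crossed each $q\in D(y,r)$, and cannot cross $q$ again. For the last claim take $x=ry$.

(b) The wall $q$ separates $y$ from the endpoints of all edges of $r$. By (a), so does each wall in $D(y,q)$. The inclusion is strict because $q\notin D(y,q)$.

(c) By (a), each $q\in D(y',r)$ separates $y'$ from $x$. So it does not separate $y$ from $y'$.

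(d) The first claim holds because $D(y,r)\subset\mathcal R\smallsetminus\{r\}$ for $r\in\mathcal R$. The second is clear if no wall of $\mathcal R$ has depth greater than $k$. Otherwise, among such walls choose $r$ of least depth. By (b), the walls in $D(y,r)$ have depth at most $k$, and there are more than $k$ of them.
\end{proof}

A wall is \textit{elementary} if it has depth $0$ at the identity. The first part of the next theorem is due to Brink and Howlett \cite{BH}. The second part comes from work of Dyer, Fishel, Hohlweg and Mark \cite{DFHM} and of Osajda and Przytycki \cite{OP}. See Przytycki and Yau \cite{PY} for this formulation.

\begin{theorem}\label{thm:shi}
There are finitely many elementary walls. For each $w\in W$, the set of elements that are separated from $1$ by the same elementary walls as $w$ has a least element in the weak order.
\end{theorem}

There are only finitely many of these least elements. \textit{From now on $C\ge1$ denotes an integer that bounds their lengths.} Applying the theorem to $y^{-1}x$ and translating by $y$ gives the form in which we use it.

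\begin{quote}
$(*)$\quad For all $x,y\in W$ there is a vertex $y'$ on a geodesic from $y$ to $x$ such that $d(y,y')\le C$ and $\Sep(y,y')$ contains every wall of $\Sep(y,x)$ that has depth $0$ at $y$.
\end{quote}

A \textit{parabolic subgroup} is a conjugate of a subgroup generated by a subset of $S$. Every finite subgroup lies in a finite parabolic subgroup \cite{Dav}, and an intersection of parabolic subgroups is parabolic \cite{Qi}. So every involution $t$ lies in a smallest parabolic subgroup $P_t$. This group is finite and generated by reflections, and $P_{gtg^{-1}}=gP_tg^{-1}$.

Finally, a group $H$ is \textit{automatic} if it has a finite generating set and a regular language of words mapping onto $H$ with the following property \cite{ECH}. If two words of the language represent equal or adjacent vertices of the Cayley graph, then for every $i$ their prefixes of length $i$ represent elements a uniformly bounded distance apart. Here a word of length less than $i$ is its own prefix of length $i$.

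\section{Meets in the weak order}\label{sec:meets}

We first iterate $(*)$. Related statements for walls of larger depth appear in \cite{DFHM}.

\begin{lemma}\label{lem:iterate}
For all $x,y\in W$ and $k\ge0$ there is a vertex $y'$ on a geodesic from $y$ to $x$ such that $d(y,y')\le Ck$ and $\Sep(y,y')$ contains every wall of $\Sep(y,x)$ that has depth less than $k$ at $y$.
\end{lemma}

\begin{proof}
Put $y_0=y$, and let $y_{j+1}$ be obtained by applying $(*)$ to $x$ and $y_j$. The vertices $y_0,\dots,y_k$ lie in this order on a geodesic from $y$ to $x$. We take $y'=y_k$.

Suppose that $r\in\Sep(y_{j+1},x)$. By Lemma \ref{lem:depth}(c) we have $D(y_{j+1},r)\subset D(y_j,r)$, and we claim that the inclusion is strict. The wall $r$ separates $y_j$ from $x$ but not from $y_{j+1}$, so it has positive depth at $y_j$. Choose $q\in D(y_j,r)$ of least depth at $y_j$. By Lemma \ref{lem:depth}(b) this depth is $0$, and by Lemma \ref{lem:depth}(a) we have $q\in\Sep(y_j,x)$. Hence $q$ separates $y_j$ from $y_{j+1}$. So $y_{j+1}$ is on the same side of $q$ as $r$, and $q\notin D(y_{j+1},r)$. This proves the claim.

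Thus a wall that separates $y_k$ from $x$ has lost depth at each of the $k$ steps, and has depth at least $k$ at $y$.
\end{proof}

One consequence is that a geodesic with both ends near a wall stays near that wall. The first inequality below is a quantitative form of a finiteness theorem of Fu \cite{Fu}.

\begin{corollary}\label{cor:wall}
Let $r$ be a reflection. Then $d(z,rz)\le 2C(\dpt(z,r)+1)$ for all $z\in W$. If $z$ lies on a geodesic from $a$ to $b$, then
\[d(z,rz)\le 2C\big(d(a,ra)+d(b,rb)+1\big).\]
\end{corollary}

\begin{proof}
For the first inequality, apply Lemma \ref{lem:iterate} with $y=z$, $x=rz$ and $k=\dpt(z,r)+1$, and use \eqref{eq:near}. For the second, note that no wall separates $z$ from both $a$ and $b$. Therefore $D(z,r)\subset D(a,r)\cup D(b,r)$, and Lemma \ref{lem:depth}(a) completes the proof.
\end{proof}

The next estimate says that an approximate lower bound for a set is approximately below its meet. The constant does not depend on the size of the set.

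\begin{proposition}\label{prop:meet}
Let $X\subset W$ be nonempty. If $\delta(y,x)\le k$ for all $x\in X$, then $\delta(y,\bigwedge X)\le Ck$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:iterate} to the geodesics from $y$ to $1$. We obtain $y'\le y$ with $d(y,y')\le Ck$ such that $N(y')$ contains no wall of depth less than $k$ at $y$. By parts (a) and (d) of Lemma \ref{lem:depth}, for $x\in X$ every wall in $N(y)\smallsetminus N(x)$ has depth less than $k$ at $y$. Hence $N(y')\subset N(x)$ for all $x\in X$. So $y'\le\bigwedge X$, and $\delta(y,\bigwedge X)\le\delta(y,y')\le Ck$.
\end{proof}

Taking $X=\{x,y\}$ gives
\begin{equation}\label{eq:two}
d(x,x\wedge y)\le C\,\delta(x,y).
\end{equation}

\section{Isomorphisms and the weak order}\label{sec:iso}

An isomorphism need not send reflections to reflections, so we begin by extending Corollary \ref{cor:wall} to all involutions.

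\begin{lemma}\label{lem:involution}
For every $K$ there is a $K'$ with the following property. If $t$ is an involution, $z$ lies on a geodesic from $a$ to $b$, and $d(a,ta)$ and $d(b,tb)$ are at most $K$, then $d(z,tz)\le K'$.
\end{lemma}

\begin{proof}
Let $K_1$ bound the lengths of all elements of the finitely many finite groups $P_u$, where $u$ is an involution with $\ell(u)\le K$. Let $r$ be a reflection in $P_t$. Then $a^{-1}ra\in P_{a^{-1}ta}$, so $d(a,ra)\le K_1$. Likewise $d(b,rb)\le K_1$. By Corollary \ref{cor:wall}, $d(z,rz)\le 2C(2K_1+1)$. Now $t$ is a product of at most $M$ reflections of $P_t$, where $M$ is the largest order of a finite parabolic subgroup. So $K'=2CM(2K_1+1)$ works.
\end{proof}

\begin{theorem}\label{thm:iso}
Let $(W,S)$ and $(W',S')$ be Coxeter systems of finite rank and let $\varphi\colon W\to W'$ be an isomorphism of groups. There is a constant $K$ such that $d\big(\varphi(\bigwedge X),\bigwedge\varphi(X)\big)\le K$ for every nonempty subset $X\subset W$.
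\end{theorem}

\begin{proof}
Take $C$ large enough for both systems, and choose $L$ so that $\varphi$ and $\varphi^{-1}$ are $L$-Lipschitz. We first find a constant $B$ such that
\begin{equation}\label{eq:order}
x\le y\quad\Longrightarrow\quad\delta(\varphi(x),\varphi(y))\le B.
\end{equation}
Let $1=v_0,v_1,\dots,v_n=y$ be a geodesic with $v_i=x$, and let $r\in N(\varphi(x))\smallsetminus N(\varphi(y))$. The wall $r$ separates $\varphi(v_i)$ from both $\varphi(v_0)$ and $\varphi(v_n)$. So it separates $\varphi(v_j)$ from $\varphi(v_{j+1})$ for some $j<i$, and also for some $j\ge i$. Call the two resulting vertices $v_j$ by the names $a$ and $b$. Then $x$ lies on a geodesic from $a$ to $b$, and by \eqref{eq:near} the reflection $r$ moves $\varphi(a)$ and $\varphi(b)$ a distance at most $2L$.

The involution $t=\varphi^{-1}(r)$ therefore moves $a$ and $b$ a distance at most $2L^2$. Lemma \ref{lem:involution} gives $d(x,tx)\le K'$, where $K'$ depends only on $W$ and $L$. Applying $\varphi$, we see that $\varphi(x)^{-1}r\varphi(x)$ lies in the ball of radius $LK'$ in $W'$. So \eqref{eq:order} holds with $B$ the size of this ball. After increasing $B$, it holds for $\varphi^{-1}$ as well.

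For arbitrary $x,y\in W$, we combine \eqref{eq:two} and \eqref{eq:order} to get
\begin{equation}\label{eq:lip}
\delta(\varphi(x),\varphi(y))\le d(\varphi(x),\varphi(x\wedge y))+\delta(\varphi(x\wedge y),\varphi(y))\le LC\,\delta(x,y)+B.
\end{equation}

Now put $u=\bigwedge X$ and $u'=\bigwedge\varphi(X)$. By \eqref{eq:order} and Proposition \ref{prop:meet}, we have $\delta(\varphi(u),u')\le CB$. The same argument for $\varphi^{-1}$ gives $\delta(\varphi^{-1}(u'),u)\le CB$, and then \eqref{eq:lip} gives $\delta(u',\varphi(u))\le LC^2B+B$. Adding the first and last of these bounds proves the theorem.
\end{proof}

\section{Meet-stable subgroups}\label{sec:stable}

\begin{definition}
For a subgroup $H\le W$, let $\hH$ be the set of meets of nonempty subsets of $H$. We call $H$ \textit{meet-stable} if $\hH$ is contained in finitely many cosets $Hx$.
\end{definition}

The set $\hH$ contains $H$ and is closed under meets. It need not be invariant under $H$, because the weak order has a preferred base point.

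\begin{theorem}\label{thm:stable}
A meet-stable subgroup of $W$ is finitely generated, undistorted, and automatic.
\end{theorem}

We fix a meet-stable subgroup $H$ for the rest of this section. The first task is to find a substitute for the missing invariance. For $m\ge0$ put
\[N_m(x)=\{r\in N(x)\mid \dpt(x,r)\le m\}.\]
We say that $x$ and $x'$ are \textit{$m$-equivalent} if $x'=hx$ for some $h\in H$ which carries $N_m(x)$ onto $N_m(x')$. The class of $x$ is determined by the coset $Hx$ and the set $x^{-1}N_m(x)x$. By Corollary \ref{cor:wall}, this set consists of reflections of length at most $2C(m+1)$. Hence \textit{$\hH$ meets only finitely many $m$-equivalence classes.}

\begin{lemma}\label{lem:types}
Suppose that $h\in H$ and that $x$ and $hx$ are $m$-equivalent.
\begin{enumerate}[(a)]
\item Let $y\in W$ and $k\le m$. Then $\delta(x,y)\le k$ if and only if $\delta(hx,hy)\le k$. In this case $h$ carries $N(x)\smallsetminus N(y)$ onto $N(hx)\smallsetminus N(hy)$.
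\item Multiplication by $h$ is an order isomorphism from $\{y\mid y\ge x\}$ to $\{y\mid y\ge hx\}$. For $y\ge x$, the elements $y$ and $hy$ are $m$-equivalent, and $y\in\hH$ if and only if $hy\in\hH$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $N(x)\smallsetminus N(y)$ is closed at $x$, and its walls of depth at most $m$ form the set $N_m(x)\cap\Sep(x,y)$. By Lemma \ref{lem:depth}(d), $\delta(x,y)\le k$ if and only if this last set has at most $k$ elements, and then it is all of $N(x)\smallsetminus N(y)$. The same holds for $hx$ and $hy$. Since $h$ carries $N_m(x)\cap\Sep(x,y)$ onto $N_m(hx)\cap\Sep(hx,hy)$, the claim follows.

(b) The case $k=0$ of (a) says that $y\ge x$ if and only if $hy\ge hx$. For $y,z\ge x$ we have $y\le z$ exactly when $y$ lies on a geodesic from $x$ to $z$. So multiplication by $h$ is an order isomorphism, and it preserves meets of elements above $x$. It also preserves $H$. An element of $\hH$ above $x$ is a meet of elements of $H$ above $x$, so membership in $\hH$ is preserved too.

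Finally, if $y\ge x$, then $N(y)=N(x)\sqcup\Sep(x,y)$. Lemma \ref{lem:depth}(c) gives $\dpt(x,r)\le\dpt(y,r)$ for $r\in N(x)$. Therefore
\[N_m(y)=\{r\in N_m(x)\cup\Sep(x,y)\mid \dpt(y,r)\le m\}.\]
The same formula holds for $hx$ and $hy$, so $h$ carries $N_m(y)$ onto $N_m(hy)$.
\end{proof}

For $b,c\in\hH$, we say that $c$ \textit{covers} $b$ if $b<c$ and no element of $\hH$ lies strictly between them. Intervals in $W$ are finite, so any $b\le c$ in $\hH$ are joined by a chain of at most $d(b,c)$ covers.

\begin{lemma}\label{lem:covers}
There is an integer $\Lambda\ge1$ such that $d(b,c)\le\Lambda$ whenever $c$ covers $b$.
\end{lemma}

\begin{proof}
Each cover $c$ of $b$ satisfies $b<bs\le c$ for some $s\in S$. If $c$ and $c'$ are distinct covers of $b$, then $c\wedge c'\in\hH$ and $b\le c\wedge c'<c$, so $c\wedge c'=b$. Hence $c$ and $c'$ cannot lie above the same $bs$, and $b$ has at most $|S|$ covers. By Lemma \ref{lem:types}(b), the distances from $b$ to its covers depend only on the $0$-equivalence class of $b$. There are finitely many such classes in $\hH$.
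\end{proof}

We now define a way of descending through $\hH$, which takes the place of the voracious projection of \cite{OP}. For $b\in\hH$ let
\[p(b)=\bigwedge\{g\in H\mid\delta(b,g)\le\Lambda\}\in\hH.\]
The set on the right is nonempty, since $b$ lies below some element of $H$. Put $m=C\Lambda$.

\begin{lemma}\label{lem:p}
Let $b,c\in\hH$.
\begin{enumerate}[(a)]
\item If $\delta(c,b)\le\Lambda$, then $p(c)\le b$. In particular $p(c)\le c$, and $p(c)<c$ unless $c=1$.
\item $d(c,p(c))\le m$.
\item If $b\le c$, then $p(b)\le p(c)$.
\item If $h\in H$ and $hc\in\hH$ is $m$-equivalent to $c$, then $p(hc)=hp(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The element $b$ is the meet of the elements $g\in H$ above it, and each of these has $\delta(c,g)\le\delta(c,b)\le\Lambda$. If $c\ne1$, then $c$ covers some $b$, and Lemma \ref{lem:covers} gives $p(c)\le b<c$.

(b) This follows from Proposition \ref{prop:meet}, because $p(c)\le c$.

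(c) We have $\delta(b,g)\le\delta(c,g)$ for all $g$, so $p(b)$ is the meet of a larger set.

(d) Let $X=\{g\in H\mid\delta(c,g)\le\Lambda\}$ and $y=p(c)$. By Lemma \ref{lem:types}(a), $p(hc)=\bigwedge hX$. The same lemma applies to $y$ by (b). It shows that $h$ carries $N(c)\smallsetminus N(y)=\Sep(c,y)$ onto $N(hc)\smallsetminus N(hy)$. The latter set therefore equals $\Sep(hc,hy)$, which means that $hy\le hc$.

For $g\in X$ we have $N(c)\smallsetminus N(g)\subset N(c)\smallsetminus N(y)$. Applying $h$ gives $N(hc)\smallsetminus N(hg)\subset N(hc)\smallsetminus N(hy)$, and so $hy\le hg$. Thus $hy\le p(hc)\le hc$. In particular $d(hc,p(hc))\le d(c,p(c))$. By symmetry these distances are equal, and hence $hy=p(hc)$.
\end{proof}

For $b\in\hH$, let $n(b)\le\ell(b)$ be the least $j$ with $p^j(b)=1$. For $i\ge0$ put
\[\gamma_b(i)=p^{\max(n(b)-i,\,0)}(b).\]
This sequence climbs from $1$ to $b$ in steps of length at most $m$, and then stays at $b$.

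\begin{lemma}\label{lem:travel}
For all $b,c\in\hH$ and $i\ge 0$ we have $d(\gamma_b(i),\gamma_c(i))\le Cm\,d(b,c)$.
\end{lemma}

\begin{proof}
Suppose first that $c$ covers $b$. Then $p(c)\le b\le c$, so Lemma \ref{lem:p}(c) gives
\[p^{j+1}(c)\le p^j(b)\le p^j(c)\qquad\text{for all } j\ge0.\]
Hence $n(b)\le n(c)\le n(b)+1$. So if $\gamma_b(i)=p^j(b)$ with $j=\max(n(b)-i,0)$, then $\gamma_c(i)$ is $p^j(c)$ or $p^{j+1}(c)$. In both cases $d(\gamma_b(i),\gamma_c(i))\le m$ by Lemma \ref{lem:p}(b).

In general, $b\wedge c\in\hH$ and $d(b,b\wedge c)+d(c,b\wedge c)\le C\,d(b,c)$ by \eqref{eq:two}. So we can pass from $b$ down to $b\wedge c$ and up to $c$ using at most $C\,d(b,c)$ covers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Choose a finite set $F$ of representatives for the cosets $Hx$ that meet $\hH$, with $1\in F$. Write each $b\in\hH$ as $b=\rho(b)f$ with $\rho(b)\in H$ and $f\in F$. Then $d(b,\rho(b))$ is uniformly bounded, $\rho$ is the identity on $H$, and $\rho(hb)=h\rho(b)$ whenever $h\in H$ and $b,hb\in\hH$.

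For $c\in\hH\smallsetminus\{1\}$ put $a(c)=\rho(p(c))^{-1}\rho(c)\in H$. These elements have bounded length in $W$, so they form a finite set $A$. For $b\in\hH$ consider the word
\[\omega_b=a(\gamma_b(1))\,a(\gamma_b(2))\cdots a(\gamma_b(n(b)))\]
in the alphabet $A$. Its prefix of length $i$ represents $\rho(\gamma_b(i))$. In particular, for $g\in H$ the word $\omega_g$ represents $g$ and has length at most $\ell(g)$. So $A$ generates $H$, and $H$ is undistorted. By Lemma \ref{lem:travel}, the language $\mathcal L=\{\omega_g\mid g\in H\}$ has the fellow traveler property required in the definition of an automatic group.

It remains to see that $\mathcal L$ is regular. We build a finite automaton whose states are the $m$-equivalence classes $[b]$ of elements of $\hH$. For each $c\in\hH\smallsetminus\{1\}$ there is a transition from $[p(c)]$ to $[c]$ labeled $a(c)$. The initial state is $[1]$, and the accepting states are the classes contained in $H$. Every word of $\mathcal L$ is accepted.

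Conversely, we show by induction on length that the label of a path from $[1]$ to a state $\kappa$ equals $\omega_b$ for some $b\in\hH$ in the class $\kappa$. Suppose that this holds for a path, and extend the path by the transition defined by $c$. Then $b=hp(c)$ for some $h\in H$, and $b$ is $m$-equivalent to $p(c)$. By Lemma \ref{lem:types}(b), the element $hc$ lies in $\hH$, satisfies $hc>b$, and is $m$-equivalent to $c$. By Lemma \ref{lem:p}(d), we have $p(hc)=b$, and so $a(hc)=a(c)$. The extended path therefore has label $\omega_{hc}$ and ends at $[hc]$. Hence the automaton accepts exactly $\mathcal L$.
\end{proof}

\section{Properties of fixed subgroups}\label{sec:fixed}

For finitely many automorphisms the result now follows quickly. Recording cosets of the fixed subgroup by the elements $x^{-1}\varphi(x)$ is a standard device, as in \cite{GT}.

\begin{proposition}\label{prop:finite}
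If $\Phi\subset\Aut(W)$ is finite, then $H=\Fix(\Phi)$ is meet-stable. Hence it is finitely generated, undistorted, and automatic.
\end{proposition}

\begin{proof}
Let $b=\bigwedge X$ with $X\subset H$. Each $\varphi\in\Phi$ satisfies $\varphi(X)=X$, so Theorem \ref{thm:iso} bounds $d(b,\varphi(b))$ independently of $X$. Thus the tuple $(b^{-1}\varphi(b))_{\varphi\in\Phi}$ takes finitely many values as $b$ ranges over $\hH$. If $b$ and $c$ give the same tuple, then $\varphi(cb^{-1})=cb^{-1}$ for all $\varphi\in\Phi$, and so $Hb=Hc$. Now apply Theorem \ref{thm:stable}.
\end{proof}

To handle infinite sets we use the fact that $W$ is linear over $\mathbb C$. The first of the two lemmas below is known (compare \cite{BaL}), and we include the short proof.

\begin{lemma}\label{lem:vtf}
If $P$ is a finitely generated subgroup of $GL_n(\mathbb C)$, then $\Aut(P)$ is virtually torsion free.
\end{lemma}

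\begin{proof}
By a theorem of Platonov, $P$ is virtually residually a finite $l$-group for all but finitely many primes $l$ (see \cite[Chapter 4]{Weh}). For such an $l$, choose a characteristic subgroup $Q$ of finite index that is residually a finite $l$-group. The automorphisms of $P$ acting trivially on both $P/Q$ and $Q/[Q,Q]Q^l$ form a subgroup of finite index in $\Aut(P)$.

Let $\alpha$ be an element of this subgroup whose order $e$ is prime to $l$. By Burnside's theorem on coprime automorphisms, $\alpha$ acts trivially on every characteristic finite $l$-quotient of $Q$, and hence on $Q$. For $x\in P$, the element $z=x^{-1}\alpha(x)$ lies in $Q$, so $x=\alpha^e(x)=xz^e$. As $Q$ is residually a finite $l$-group, $z=1$. Thus $\alpha$ is trivial. Intersecting the subgroups obtained from two different primes gives a torsion free subgroup of finite index.
\end{proof}

For a subgroup $\cA\le\Aut(W)$, let $\Per(\cA)$ be the subgroup of elements of $W$ with finite $\cA$-orbit.

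\begin{lemma}\label{lem:per}
Let $\cA\le\Aut(W)$. Then $\Per(\cA)$ is finitely generated, $\cA$ acts on it through a finite group, and $\Per(\cA)=\Per(\cA_0)$ for some finitely generated $\cA_0\le\cA$.
\end{lemma}

\begin{proof}
Fix a faithful representation $\iota\colon W\to GL_n(\mathbb C)$. The group $\Aut(W)$ acts by precomposition on the affine variety $\operatorname{Hom}(W,GL_n(\mathbb C))$. For $\mathcal B\le\Aut(W)$, let $V(\mathcal B)$ be the Zariski closure of the orbit $\iota\mathcal B$.

The points of $V(\mathcal B)$ that lie on two irreducible components form a proper closed invariant subset, which must miss the dense orbit. So $\iota$ lies on a unique component $V^\circ(\mathcal B)$. Its stabilizer $\mathcal B^\circ$ has finite index in $\mathcal B$. For $w\in W$, the following conditions are equivalent.
\begin{enumerate}[(i)]
\item The function $\sigma\mapsto\sigma(w)$ is constant on $V^\circ(\mathcal B)$.
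\item $w\in\Fix(\mathcal B^\circ)$.
\item $w\in\Per(\mathcal B)$.
\end{enumerate}
Indeed, (i) implies (ii) because $\iota$ is faithful, and (ii) implies (iii) because $\mathcal B^\circ$ has finite index. If (iii) holds, then the function takes finitely many values on $V(\mathcal B)$, and so it is constant on each component.

Choose a finitely generated $\cA_0\le\cA$ for which $\dim V^\circ(\cA_0)$ is as large as possible. The group $\cA_0^\circ$ is finitely generated, so $P=\Per(\cA_0)=\Fix(\cA_0^\circ)$ is finitely generated by Proposition \ref{prop:finite}. Let $\cA_1$ be finitely generated with $\cA_0\le\cA_1\le\cA$. Then $V^\circ(\cA_0)\subset V^\circ(\cA_1)$, and the choice of $\cA_0$ forces equality. Hence $\Per(\cA_1)=P$. So $\cA_1$ preserves $P$, and acts on it through a finite group because $P$ is finitely generated.

It follows that $\cA$ preserves $P$ and that its image in $\Aut(P)$ is a torsion group. By Lemma \ref{lem:vtf} this image is finite. In particular $\Per(\cA)=P$.
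\end{proof}

\begin{theorem}\label{thm:main}
Let $W$ be a finitely generated Coxeter group and let $\Phi$ be any subset of $\Aut(W)$. Then $\Fix(\Phi)$ is finitely generated, undistorted in $W$, and automatic. Moreover, $\Fix(\Phi)=\Fix(\Phi_0)$ for some finite subset $\Phi_0\subset\Phi$.
\end{theorem}

\begin{proof}
Let $\cA$ be the group generated by $\Phi$, and let $\cA_0$ and $P=\Per(\cA)$ be as in Lemma \ref{lem:per}. Choose a finite $\Phi_0\subset\Phi$ such that the group it generates contains $\cA_0$ and has the same finite image in $\Aut(P)$ as $\cA$. An element fixed by $\Phi_0$ lies in $\Per(\cA_0)=P$, and so it is fixed by all of $\cA$. Thus $\Fix(\Phi)=\Fix(\Phi_0)$, and Proposition \ref{prop:finite} applies.
\end{proof}

\begin{corollary}
Let $H$ be either $\Fix(\Phi)$ for a subset $\Phi\subset\Aut(W)$, or $\Per(\cA)$ for a subgroup $\cA\le\Aut(W)$. Then $H$ is finitely presented and has at most quadratic Dehn function. Every torsion free subgroup of finite index in $H$ has a finite classifying space.
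\end{corollary}

\begin{proof}
By Lemma \ref{lem:per}, $\Per(\cA)$ is the fixed subgroup of the kernel of the action of $\cA$ on it. So $H$ is automatic in both cases. Automatic groups are finitely presented, satisfy a quadratic isoperimetric inequality, and are of type $FP_\infty$ \cite{ECH}.

A torsion free subgroup $H_0$ of finite index acts freely on the Davis complex, so it has finite cohomological dimension. Its classifying space is therefore finitely dominated. Since $H_0$ is a torsion free subgroup of a CAT(0) group, $\widetilde K_0(\mathbb ZH_0)=0$ by Bartels and L\"uck \cite{BL}. Hence Wall's finiteness obstruction vanishes.
\end{proof}

When $W$ has no irreducible affine parabolic subgroup of rank at least three, the fixed subgroup of an automorphism is even cocompactly cubulated \cite{Fio,FLS}. This cannot hold in general, as the identity automorphism of the $(3,3,3)$ triangle group shows. We expect the following weaker statement to be true, but we do not prove it.

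\begin{conjecture}
For every finitely generated Coxeter group $W$ and every $\Phi\subset\Aut(W)$, the group $\Fix(\Phi)$ is biautomatic and acts properly and cocompactly on a CAT(0) space.
\end{conjecture}

For biautomaticity, what is missing is an analog of Lemma \ref{lem:travel} that allows the base point of the weak order to move.

\end{document}
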